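\documentclass[twoside,11pt]{amsart}
\usepackage{latexsym,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\pf}{{\em Proof} : }
\newcommand{\epf}{\hfill$\Box$\medskip}

\begin{document}

\title[SYMPLECTIC KNOT SURGERY DETERMINES THE KNOT]
{SYMPLECTIC KNOT SURGERY $4$-MANIFOLDS\\ DETERMINE HYPERBOLIC FIBERED KNOTS}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We classify the symplectic $4$-manifolds $E(n)_K$, for $n\geq 1$ and $K$ a hyperbolic fibered knot, up to deformation equivalence. The oriented knot, taken up to mirror image, is a complete invariant. This proves the symplectic form of the Fintushel--Stern knot surgery conjecture for these knots. The key step is a rigidity theorem: the pseudo-Anosov monodromy of a knot can be reconstructed from the periods and linking numbers of its periodic orbits.
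\end{abstract}

\maketitle

\section{Introduction}

Once many $4$-manifolds of one homeomorphism type have been constructed, the central problem is to decide which of them are the same. For simply connected symplectic manifolds the standard tool is the Seiberg-Witten invariant. It allowed J. Park \cite{p} to separate his manifolds with $b_2^+=1$ from the rational surfaces, but it gave him no way to compare his manifolds with one another (\cite{p}, Remarks 4 and 7).

This difficulty takes its sharpest form in the knot surgery of R. Fintushel and R. Stern \cite{fs1}. A knot $K\subset S^3$ gives a manifold $E(n)_K$ homeomorphic to the elliptic surface $E(n)$, and the Seiberg-Witten invariant of $E(n)_K$ records only the Alexander polynomial of $K$. Fintushel and Stern conjectured that the smooth manifold $E(2)_K$ determines $K$ itself (\cite{fs2}; see also \cite{d}). The conjecture has to be read up to mirror image \cite{a}. When $K$ is oriented and fibered, $E(n)_K$ carries a symplectic form $\omega_K$, and its Gromov invariant again records only the Alexander polynomial \cite{ip}. The examples of \cite{fs3}, which have equal Seiberg-Witten invariants, are distinguished by their covering spaces. The inequivalent symplectic forms of \cite{mt} are distinguished by their Chern classes. Neither method helps with $E(n)_K$.

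In this paper we settle the symplectic form of the conjecture for hyperbolic fibered knots. Two symplectic manifolds are called {\em deformation equivalent} if, after a diffeomorphism, their forms are joined by a path of symplectic forms. Our main result is the following.

\begin{theorem}\label{main}
Let $n\geq 1$, and let $K$ and $K'$ be oriented hyperbolic fibered knots in $S^3$. Then $(E(n)_K,\omega_K)$ and $(E(n)_{K'},\omega_{K'})$ are deformation equivalent if and only if $K'$ is isotopic, as an oriented knot, to $K$ or to the mirror image of $K$.
\end{theorem}

Thus the classification of hyperbolic fibered knots, up to mirror image, embeds in the classification of symplectic manifolds homeomorphic to ${\mathbf{CP}}^2\sharp 9\overline{\mathbf{CP}}^2$, and likewise for the $K3$ surface.

The periodic orbits of the monodromy of $K$ give pseudo-holomorphic tori in $E(n)_K$. In Section 3 we show that a deformation equivalence matches these tori and preserves their linking. Since $E(n)_K$ is simply connected, the knot group is not visible in it, and the main task is to recover the knot from linking alone. Let $\OO(K)$ be the set of closed orbits of the pseudo-Anosov suspension flow on $S^3-K$, and let $|x|$ be the period of an orbit $x$. In Section 4 we prove

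\begin{theorem}\label{rigid}
Let $K,K'$ be oriented hyperbolic fibered knots, with pseudo-Anosov monodromies $\psi,\psi'$. Let $\Phi:\OO(K)\to\OO(K')$ be a bijection which preserves periods. Suppose there are $\epsilon=\pm1$ and $r\in\Q$ such that
\begin{equation}\label{link}
\lk(\Phi x,\Phi y)=\epsilon\,\lk(x,y)+r\,|x||y|\qquad\text{for all }x\neq y .
\end{equation}
Then $\Phi$ is induced by a homeomorphism $G$ of the fibers which conjugates $\psi$ to $\psi'^{\,\tau}$, where $\tau=\pm1$. The map $G$ preserves orientation if and only if $\epsilon\tau=1$.
\end{theorem}

Section 5 completes the proof of Theorem~\ref{main}. We do not prove the smooth conjecture, and we do not treat non-hyperbolic knots.

The count of tori below refines those of Taubes \cite{t} and Ionel--Parker \cite{ip}, in the spirit of the unremovable orbits of Asimov--Franks \cite{af}. Topological refinements of curve counts have been used to detect non-isotopic symplectic forms in \cite{lw} and \cite{sw}. Theorem~\ref{rigid} uses a construction of Fried \cite{f}. The closest results to it that we know are the theorem of Barthelm\'e--Frankel--Mann \cite{bfm}, which recovers a flow on a given manifold from the free homotopy classes of its orbits, and Simon's work on linking numbers of modular knots \cite{s}. In our setting the manifold is not given.

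\section{Preliminaries}

We collect here what we need about pseudo-Anosov maps and about knot surgery.

Let $K$ be an oriented hyperbolic fibered knot with exterior $M$ and meridian $m$. Collapse the boundary of a fiber to a point $P$. This gives a closed oriented surface $\Sigma$, and the monodromy is represented by a pseudo-Anosov map $\psi$ of $(\Sigma,P)$, where $P$ may have one prong. We identify $\OO=\OO(K)$ with the set of periodic orbits of $\psi$ other than $P$. For a $1$-cycle $\gamma$ in $S^3-K$ put $|\gamma|=\lk(\gamma,K)$. On $\OO$ this is the period. The mirror image of $K$ has monodromy $\psi^{-1}$ on the same oriented surface. It has the same periodic orbits, with opposite linking numbers.

We use the standard properties of $\psi$ (\cite{flp}). It is mixing, its periodic points are dense, and each stable or unstable leaf through a regular periodic point is dense and contains no other periodic point. Near a regular point there are flat coordinates $(s,u)$, where $\psi$ contracts $s$ and expands $u$. The fixed point index $\ind(x)$ of $\psi^{|x|}$ at a point of $x\in\OO$ is never zero. For regular $x$ it is $-1$ or $+1$, according as the return map preserves or reverses the unstable direction. So in that case it depends only on the mod $2$ homology class of $x$ in the complement of $K$ and the singular orbits.

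\begin{lemma}\label{aux}
Let $S\subset\OO$ be finite. For infinitely many primes $p$ there is an orbit $y$ of period $p$ such that each $v_x=\lk(x,y)$, $x\in S$, is prime to $2p|x|$, and the numbers $v_x/|x|$ are pairwise distinct.
\end{lemma}

\pf The flow extends continuously to the compact manifold obtained by blowing up $K$ and $S$. So there is $C$ with $|\lk(x,y)|\leq C|y|$ for all $x\in S$ and $y\notin S$. Put $u_x=1+2|x|B_x$ with distinct integers $B_x>C$. Let $q$ be a multiple of $2\prod|x|$ which exceeds all the numbers $u_x+C$ and $|x'|u_x$.

Linking numbers with $S$, taken mod $q$, define a regular cover of $M-S$ with group $(\Z/q)^S$. The meridians of $S$ lie in a fiber, so the cover is connected over the fiber. Hence it is the mapping torus of a lift $\tilde\psi$ which is pseudo-Anosov on a connected surface. Let $U$ be the deck transformation $(u_x)$. Take a small rectangle $R$ lying over no fixed point of $\psi$ and no point of $S$. By mixing, $\tilde\psi^p(R)$ crosses $U(R)$ completely for all large $p$, so $U^{-1}\tilde\psi^p$ has a fixed point in $R$. For a large prime $p\equiv1\pmod q$ we obtain an orbit $y$ of period $p$ with $v_x\equiv u_x\pmod q$.

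If $v_x=jp$, then $|j|\leq C$ and $u_x\equiv j\pmod q$, which is impossible. The other assertions follow from the congruences.
\epf

\noindent{\bf Definition} A {\em linking function} is a rational linear combination of $|\cdot|$ and finitely many functions $\lk(\cdot,w)$ with $w\in\OO$. It is defined on every $1$-cycle which misses $K$ and the orbits $w$ involved.

\begin{lemma}[after Fried \cite{f}]\label{fried}
Let $z\neq P$ be a regular point of $\Sigma$. There are arbitrarily small discs $Q$, with $z$ in their interior, and linking functions $h$ such that $h(y)=\#(y\cap Q)$ for every $y\in\OO$ not involved in $h$. The orbits involved can be chosen outside any given finite set.
\end{lemma}

\pf Take a small flat rectangle $R$ around $z$ with periodic points $p,q$ at two opposite corners. Let $A=\psi^k$ and $B=\psi^l$, where $k$ and $l$ are large even multiples of the periods of $p$ and $q$. Then $A$ maps a thin strip along the stable side of $R$ through $p$ affinely onto a thin strip along the unstable side through $p$. The map $B$ does the same at $q$. Hence there are $t_1,t_2\in R$ with $A(t_1)=t_2$ and $B(t_2)=t_1$. As $k,l\to\infty$ they tend to the other two corners, which are not periodic.

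So the quadrilateral $Q=pt_1qt_2$ contains $z$, and
\[A[p,t_1]=[p,t_2],\qquad B[q,t_2]=[q,t_1].\]
Perturb the sides $[p,t_1]$ and $[q,t_2]$ slightly, and the other two sides with them, so that $\partial Q$ has no periodic points except its vertices. Add to $Q$ the strips swept out by these two sides under the flow for times $k$ and $l$. We get a $2$-chain whose boundary is an integer combination of the orbits of $p$, $q$ and $t_1$. Any other closed orbit misses the strips and crosses $Q$ positively. Let $h$ be linking with this boundary.
\epf

Let $x_1,x_2$ be regular orbits, possibly equal, with base points $p_i\in x_i$. A {\em connection} from $x_1$ to $x_2$ is a pair $b=(q,j)$, where $j\in\Z$, the point $q\in W^u(p_1)$ is not periodic, and $\psi^j(q)\in W^s(p_2)$. We write
\[u(b)=q,\qquad s(b)=\psi^j(q),\qquad |b|=j,\]
and call the orbit of $q$ the {\em support} of $b$. We also regard $b$ as a path in $S^3-K$. It runs along the unstable leaf from $p_1$ to $q$, follows the flow for time $j$, and runs along the stable leaf to $p_2$. It misses all closed orbits other than $x_1,x_2$. The connections with the same support as $b$ form the free $\Z^2$-orbit
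\[x_1^\alpha\,b\,x_2^\beta=(\psi^{-\alpha|x_1|}q,\ j+\alpha|x_1|+\beta|x_2|).\]

We use {\em shadowing} in the following form. Fix finitely many connections between regular orbits, and a finite set $L$ of other closed orbits. Form a closed path from these connections, inserting a sufficiently high power of the relevant orbit at each junction. Then a unique closed trajectory of the flow stays close to the corresponding chain of flow segments, and it is freely homotopic to the path in $M-L$. If $b$ goes from $x_1$ to $x_2$ and $c$ goes back, we write $z(b,c;n_1,n_2)$ for the orbit which shadows $x_1^{n_1}bx_2^{n_2}c$.

A {\em polygon} is a closed curve in $\Sigma$ whose sides lie alternately in $W^u(x_1)$ and $W^s(x_2)$, with non-periodic corners. Every point of $\Sigma$ is surrounded by arbitrarily small polygons. For a corner $q$, choose $0\leq j<|x_1|$ and $0\leq j'<|x_2|$ with $\psi^{-j}q\in W^u(p_1)$ and $\psi^{j'}q\in W^s(p_2)$. Put $b_q=(\psi^{-j}q,\,j+j')$. In the complement of any closed orbits other than $x_1,x_2$, a polygon $\gamma$ with successive corners $q_i$ satisfies
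\begin{equation}\label{poly}
[\gamma]=\pm\sum_i(-1)^i\,b_{q_i}.
\end{equation}

\medskip
Next we recall knot surgery (\cite{fs1}, \cite{g}). Let $\varphi$ be an area-preserving diffeomorphism of the fiber of $M$ which is the identity near the boundary and represents the monodromy. The area form induces a closed $2$-form $\omega_\varphi$ on the mapping torus $M$. Give $S^1\times M$ the form $d\theta\wedge dt+\omega_\varphi$, where $t$ is the coordinate on the base circle of $M$.

Fix an elliptic fibration on $E(n)$ with a section and with only nodal singular fibers, and fix a smooth fiber $F={\mathbf R}^2/\Z^2$. Take a K\"ahler form and deform it to a product near $F$, keeping it invariant under fiberwise inversion. Gluing $S^1\times m$ to a parallel copy of $F$ gives
\[E(n)_K=(E(n)-\nu F)\cup(S^1\times M)\]
with its symplectic form $\omega_K$. By Moser's argument the deformation class does not depend on $\varphi$ or on the areas chosen. Both $E(n)-\nu F$ and $E(n)_K$ are simply connected. The fiber class $f$ is primitive, and the canonical class is $(n-2+2g)f$, where $g\geq1$ is the genus of $K$. A closed orbit $x$ gives a torus $T_x=S^1\times x$ in the class $|x|f$.

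\begin{lemma}\label{mirror}
A fibered knot and its mirror image give symplectomorphic manifolds. The symplectomorphism takes each $T_x$ to $T_x$ and reverses $\theta$.
\end{lemma}

\pf The map $(\theta,t)\mapsto(-\theta,-t)$ identifies the symplectic pieces built from $\varphi$ and $\varphi^{-1}$. It extends over $E(n)-\nu F$ by fiberwise inversion.
\epf

The next lemma is a variant of the smoothings in \cite{gk} and \cite{cc}.

\begin{lemma}\label{model}
Given $D$, we can choose $\varphi$ so that its orbits of period at most $D$ are of two kinds. The {\em inner} orbits are the $x\in\OO$ with $|x|\leq D$, and their indices are non-zero and equal to $\ind(x)$. The {\em collar} orbits lie in a collar of the boundary in which $\varphi$ rotates every circle.
\end{lemma}

\pf Near a $k$-pronged point there is a complex coordinate $z$ in which the area form is $|z|^{k-2}dA$. In such coordinates $\psi$ is a rotation through a multiple of $2\pi/k$, composed with the time-one Hamiltonian flow of $H=c\,\mathrm{Im}\,z^k$.

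At the singular points other than $P$, replace the area form on $|z|<\delta$ by a smooth positive rotation-invariant one, and keep the same formula. The function $\mathrm{Re}\,z^k$ is strictly monotone along the new flow away from $0$. So $0$ is the only periodic point which stays in these charts. Its index is $1-k$ if the return map fixes the prongs and $1$ otherwise, as for $\psi$.

At $P$, replace $H$ by $\chi(|z|)H$. Here $\chi$ vanishes on $[0,\delta]$, increases strictly on $[\delta,2\delta]$, and equals $1$ afterwards. For $|z|>\delta$ the new flow has no periodic points: $\arg z$ is strictly monotone within each sector where $H\neq0$, and $|z|$ is strictly monotone on the rays $H=0$. On $\delta/2\leq|z|\leq\delta$ let the angle of rotation vary with $|z|$. Choose it to vanish near $|z|=\delta/2$ and to give the correct mapping class relative to that circle. Then remove the disc $|z|<\delta/2$.

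For small $\delta$, an orbit of period at most $D$ which meets a modified region stays in the charts. This proves the lemma.
\epf

\section{A Main Construction}

In this section we count pseudo-holomorphic links of tori in a fixed isotopy class, and we use the count to match the orbits of two knots.

Let $(X,\omega)$ be a closed simply connected symplectic $4$-manifold. Let $f\in H_2(X;\Z)$ be primitive, with $f^2=c_1\cdot f=0$. A {\em link} is an ordered collection of disjoint embedded oriented tori $T_i$ with $[T_i]=k_if$ and $k_i>0$. Since $H_3(X)=0$, the kernel of $H_2(X-T_i)\to H_2(X)$ is the group of rim tori, which is $H_1(T_i)$. For distinct $i,j,l$ we define
\[w(i;j,l)=k_l[T_j]-k_j[T_l]\ \in\ H_1(T_i;\Z).\]
For three inner tori in $E(n)_K$, with a fixed sign convention for rim tori,
\begin{equation}\label{w}
w(x;y,z)=\big(|z|\lk(x,y)-|y|\lk(x,z)\big)\,\theta ,
\end{equation}
where $\theta\in H_1(T_x)$ is the circle factor. Indeed, $y$ is homologous in $M-x$ to $|y|m+\lk(x,y)\mu_x$, where $\mu_x$ is the meridian of $x$.

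\medskip
\noindent{\bf Definition} An isotopy class $\LL$ of links is {\em admissible} if
\begin{enumerate}
\item[(a)] for all $j\neq l$ there is $i$ with $w(i;j,l)\neq0$, and
\item[(b)] for each $j$, no prime divides $k_j$ and all the classes $w(i;j,l)$.
\end{enumerate}

\begin{lemma}\label{compact}
Let $J_\nu\to J$ be tame almost complex structures, and take $J_\nu$-holomorphic links in an admissible class $\LL$. Suppose that each component converges smoothly to an unbranched cover of an embedded $J$-holomorphic torus. Then these covers have degree one, and their images form a link in $\LL$.
\end{lemma}

\pf The limit tori represent multiples of $f$. By positivity of intersections, any two of them are equal or disjoint.

Suppose that $T_j$ and $T_l$ have the same limit torus $C$. We show that $w(i;j,l)=0$ for every $i$, contrary to (a). This is clear if $T_i$ has a different limit, because then $T_j$ and $T_l$ lie in a tube $N=C\times D^2$ disjoint from $T_i$.

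So let all three tori converge to $C$. Pass to a finite cover $\tilde C\times D^2$ of $N$ in which they lift to unions of disjoint graphs of functions $\sigma_a:\tilde C\to{\mathbf C}$. Subtracting the equations of two graphs shows that $\sigma_a-\sigma_b$ solves a linear elliptic equation. Its coefficients converge to those of the normal Cauchy--Riemann operator $\mathbf D$ of $\tilde C$. After normalizing in $L^2$ and passing to a subsequence, $\sigma_a-\sigma_b$ therefore converges in $C^1$ to a non-zero element of $\ker\mathbf D$.

The zeros of such an element are isolated and positive, and the normal bundle is trivial. So it has no zeros. Any two non-zero elements of $\ker\mathbf D$ are then homotopic as maps to ${\mathbf C}-0$: join them linearly, or rotate if they are negative multiples of each other. Thus all the functions $\arg(\sigma_a-\sigma_b)$ define the same class in $H^1(\tilde C)$.

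Let $\zeta$ be the coordinate on $D^2$. The second cohomology of the complement of the graphs over $T_i$ is spanned by $H^2(\tilde C)$ and the products of $H^1(\tilde C)$ with the classes $\arg(\zeta-\sigma_a)$. Hence all the other graphs are rationally homologous in this complement. Projecting to $N-T_i$ gives $w(i;j,l)=0$.

The limit tori are therefore disjoint. If $T_j$ converges to a $k$-fold cover of $C$, then $[T_j]=k[C]$ in the complement of the other components. So $k$ divides $k_j$ and every $w(i;j,l)$, and $k=1$ by (b).
\epf

\begin{proposition}\label{invariant}
Let $\LL$ be admissible. For generic tame $J$ there are finitely many $J$-holomorphic links in $\LL$. Their number $\mathcal N(\LL)$, counted with the product of the usual signs of the components, depends only on $\LL$ and the deformation class of $\omega$.
\end{proposition}

\pf Take a generic path $(\omega_t,J_t)$ with generic ends. The components of a link are simple curves of index zero with distinct images. By standard transversality (\cite{ms}), the $J_t$-holomorphic links form an oriented $1$-manifold whose boundary orientations are the products of the signs of \cite{t}. The isotopy class is locally constant on it. It remains to prove that the part belonging to $\LL$ is compact, and the same argument gives finiteness at the ends.

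Along a generic path, a simple curve $C$ of genus $h$ has index $2(h-1+c_1\cdot C)\geq-1$. So spheres have $c_1\cdot C>0$ and tori have $c_1\cdot C\geq0$. Since $c_1\cdot f=0$, a stable map of genus one in a class $kf$ has no non-constant spherical component and does not cover a sphere. It is thus an unbranched cover of a simple torus. That torus represents a multiple of $f$, so it is embedded by the adjunction formula. Gromov compactness and Lemma~\ref{compact} now apply.
\epf

We compute this count for $X=E(n)_K$. Let $S=\{x\in\OO:|x|\leq N\}$, where $N$ is so large that $S$ contains all singular orbits and has at least two elements. By Lemma~\ref{aux} choose orbits $y,y'$ of odd prime periods $p'>p>N$, with linking numbers $v_x,v'_x$. Let $\LL_N$ be the class of the link formed by $T_y$, $T_{y'}$ and the $T_x$ with $x\in S$. For $x\neq x'$ in $S$, formula (\ref{w}) gives the following coefficients of $\theta$.
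\begin{align*}
w(y;x,x')&:\ |x'|v_x-|x|v_{x'}&&\text{is non-zero,}\\
w(x';x,y)&:\ p\,\lk(x',x)-|x|v_{x'}&&\text{is prime to }p,\\
w(x;y,y')&:\ p'v_x-pv'_x&&\text{is even and prime to }pp',\\
w(y;x,y')&:\ p'v_x-|x|\lk(y,y')&&\text{is prime to }|x|.
\end{align*}
The same holds with $y$ and $y'$ exchanged. So $\LL_N$ is admissible, and it also satisfies
\begin{enumerate}
\item[(c)] for each $i$ there are $j,l$ with $w(i;j,l)\neq0$.
\end{enumerate}

\begin{proposition}\label{count}
$($i$)$ If an admissible class $\LL$ in $E(n)_K$ satisfies {\rm(c)} and $\mathcal N(\LL)\neq0$, then $\LL$ contains a link of tori $T_x$ with $x\in\OO$.\\
$($ii$)$ $\mathcal N(\LL_N)\neq0$.
\end{proposition}

\pf {\em A model structure} - Take $\varphi$ from Lemma~\ref{model}, with $D$ the largest of the $k_i$. Choose a tame $J_0$ as follows. On $S^1\times M$ it is $S^1$-invariant, takes $\partial_\theta$ to the suspension vector field, and preserves the tangent planes of the fibers of $M$. On $E(n)-\nu F$ it makes the elliptic fibration holomorphic, and it is the K\"ahler structure near the nodal fibers.

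Extend $\omega_\varphi$ to a closed form $\beta$ on $X$ by the pull-back of an area form on the base of the elliptic fibration. Then $\beta$ is non-negative on complex lines, and $\beta\cdot f=0$. So each component of a $J_0$-curve in a class $kf$ is tangent to $\ker\beta$. For $k\leq D$ it is therefore an elliptic fiber, or $S^1$ times a collar orbit or an inner orbit.

We dispose of the nodal fibers by the perturbation of \cite{l}. Let $V$ be the preimage of small closed discs around the critical values. Let $\alpha$ be the real part of a nowhere vanishing holomorphic $2$-form near $V$. It is exact on $V$, since it vanishes on the fibers. The structure defined on $V$ by the K\"ahler metric and the form $\omega+\eta\alpha$, for small $\eta>0$, has $\alpha>0$ on its complex lines. This is an open condition. Hence there are generic $J_\nu\to J_0$ with no closed curves inside $V$.

Every limit of $J_\nu$-tori in a class $kf$, with $k\leq D$, then covers an embedded $J_0$-torus. By Lemma~\ref{compact}, for large $\nu$ each $J_\nu$-holomorphic link in $\LL$ is $C^1$-close to a $J_0$-holomorphic link in $\LL$.

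{\em Proof of $($i$)$} - Consider a $J_0$-holomorphic link in $\LL$. Suppose one component is an elliptic fiber. In its complement, all the other components are homologous to multiples of a parallel fiber, which contradicts (c). Suppose instead that there is no such fiber but some component comes from a collar orbit. Push one that is nearest to $\partial M$ slightly outward. The other components then lie in a smaller copy of $S^1\times M$, whose second homology is $\Z$. This contradicts (c) again. So all components are inner.

{\em Proof of $($ii$)$} - The signed number of $J_\nu$-tori which are $C^1$-close to an inner torus $T_x$ is a local degree, so any small regular perturbation computes it. Perturb $\varphi$ near $x$ so that the nearby orbits of period $|x|$ are non-degenerate. The nearby tori are then the products of $S^1$ with these orbits. Each is regular and has the sign of its fixed point index (\cite{ip}). Indeed, its normal operator is $\partial_\theta+A$, where $A$ is the invertible self-adjoint operator of the orbit, and only the constant Fourier mode contributes to the sign. So the local degree is $\ind(x)$.

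In a $J_0$-holomorphic link of class $\LL_N$, the components with $k_i\leq N$ are $\#S$ distinct inner tori. Hence they come from all the orbits of $S$, in some order. The other two come from regular orbits $z,z'$ of periods $p,p'$. Every $w(x;z,z')$ with $x\in S$ is even, so $\lk(x,z)\equiv\lk(x,z')\pmod 2$. Thus $z$ and $z'$ are homologous mod $2$ in $M-S$, and $\ind(z)\ind(z')=1$. Every such link therefore contributes the same non-zero number $\prod_{x\in S}\ind(x)$, and there is at least one.
\epf

\begin{theorem}\label{match}
Suppose that $E(n)_K$ and $E(n)_{K'}$ are deformation equivalent. Then there is a period-preserving bijection $\Phi:\OO(K)\to\OO(K')$ which satisfies {\rm(\ref{link})} for some $\epsilon$ and $r$. Moreover, for each finite $L\subset\OO(K)$ there is an orientation-preserving diffeomorphism $E(n)_K\to E(n)_{K'}$ which, for all $x\in L$, takes the oriented torus $T_x$ to $T_{\Phi x}$ and takes $\theta\in H_1(T_x)$ to $\epsilon\theta$.
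\end{theorem}

\pf The equivalence preserves the canonical class, which is a positive multiple of $f$. So it preserves $f$. By Propositions~\ref{invariant} and \ref{count}, the image of $\LL_N$ contains a link of inner tori. Hence, for each large $N$, some diffeomorphism takes $T_x$ to $T_{\Phi_Nx}$ for all $|x|\leq N$, where $\Phi_N$ is injective and preserves periods. Exchanging $K$ and $K'$ shows that $\Phi_N$ is a bijection between the sets of orbits of period at most $N$.

The diffeomorphism preserves the classes $w$. By (c) and (\ref{w}) it takes $\theta\in H_1(T_x)$ to $\epsilon_x\theta$ for some sign $\epsilon_x$. Each period has finitely many orbits. So a diagonal argument gives $\Phi$ and signs $\epsilon_x$ which agree, on each finite set, with the data of one of these diffeomorphisms.

Put $a(x,y)=\lk(x,y)/|x||y|$ and $a'(x,y)=\lk(\Phi x,\Phi y)/|x||y|$. By (\ref{w}),
\[a'(x,y)-a'(x,z)=\epsilon_x\big(a(x,y)-a(x,z)\big).\]
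Given $x\neq y$, Lemma~\ref{aux} gives $z$ for which
\[a(x,y)-a(x,z),\qquad a(y,z)-a(y,x),\qquad a(z,x)-a(z,y)\]
are all non-zero. Their sum is zero, and it remains zero when they are multiplied by $\epsilon_x,\epsilon_y,\epsilon_z$ respectively. So these three signs agree, and $\epsilon_x=\epsilon$ is constant. The symmetric function $a'-\epsilon a$ is now independent of its second variable. Hence it is a constant $r$.
\epf

\section{Pseudo-Anosov Maps with the Same Linking Numbers}

In this section we prove Theorem~\ref{rigid}. We show first that $\Phi$ extends to the heteroclinic orbits between two fixed closed orbits, and then that it preserves their order along the leaves.

Choose distinct regular orbits $x_1,x_2$ whose images $x_i'=\Phi x_i$ are regular. Put $k_i=|x_i|$, and choose base points $p_i\in x_i$ and $p_i'\in x_i'$. Throughout this section, linking functions do not involve these four orbits. By (\ref{link}), the linking functions $h$ for $K$ correspond bijectively to the linking functions $h'$ for $K'$, so that $h(y)=h'(\Phi y)$ wherever either side is defined. We write $[\gamma]=[\gamma']$ for $1$-cycles if $h(\gamma)=h'(\gamma')$ for all $h$.

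\begin{lemma}\label{limit}
Let $y_\nu$ shadow $x_1^{n_1}bx_2^{n_2}c$, where $b,c$ are fixed connections and $n_1,n_2\to\infty$. Then, along a subsequence, $\Phi y_\nu$ shadows a fixed cyclic sequence of connections among $x_1',x_2'$, with all inserted powers tending to infinity. This sequence visits both $x_1'$ and $x_2'$. The first assertion also holds if $y_\nu$ shadows $x_i^{n_i}b$ for a fixed connection $b$ from $x_i$ to itself.
\end{lemma}

\pf Apply Lemma~\ref{fried} at $p_i'$ to get discs $Q_i$ and functions $h_i'$. Take the discs so small that $\psi'^j(Q_i)$ misses $Q_1\cup Q_2$ for $0<j<k_i$, and $\psi'^{k_i}(Q_i)$ lies in a flat chart about $p_i'$ and misses the other disc. Then $h_i(x_j)=h_i'(x_j')=\delta_{ij}$. So, for large $\nu$,
\[\#(\Phi y_\nu\cap Q_i)=n_i+\text{const},\qquad |\Phi y_\nu|=n_1k_1+n_2k_2+\text{const}.\]
In the last case of the lemma, the missing exponent is read as $0$.

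After a visit to $Q_i$, the next visit to $Q_1\cup Q_2$ takes at least $k_i$ steps. Equality holds only for a return to $Q_i$, during which the orbit follows $x_i'$. By the two formulas, the total excess time is bounded. Hence $\Phi y_\nu$ consists of boundedly many runs along $x_1'$ or $x_2'$, joined by segments of bounded length.

Pass to a subsequence along which the length of each run is constant or tends to infinity, and absorb the former runs into the joining segments. Each joining segment then converges to a segment which starts on $W^u(p_i')$ and ends on $W^s(p_j')$ for some $i,j$. This is a connection. If $n_i\to\infty$, there is a long run along $x_i'$.
\epf

\begin{lemma}\label{connections}
After possibly replacing $\psi'$ by $\psi'^{-1}$ and moving $p_2'$ along its orbit, there are $\Z^2$-equivariant bijections $b\mapsto b'$ and $c\mapsto c'$ with the following properties. The first takes connections from $x_1$ to $x_2$ to connections from $x_1'$ to $x_2'$, and the second does the same in the opposite direction. Moreover
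\[|b'|=|b|,\qquad [bc]=[b'c'],\qquad \Phi z(b,c;n_1,n_2)=z(b',c';n_1,n_2),\]
where the last equation holds for all $n_1,n_2$ exceeding a bound which depends on $b$ and $c$.
\end{lemma}

\pf Consider the supports of connections among $x_1,x_2$. Let $\mathcal Z$ be the monoid of finite sums of supports which contain as many terms from $x_1$ to $x_2$ as from $x_2$ to $x_1$. Its indecomposable elements are the single homoclinic supports and the {\em pairs} $B+C$, where $B$ goes from $x_1$ to $x_2$ and $C$ goes back.

Call $h$ {\em reduced} if $h(x_1)=h(x_2)=0$. A reduced function has a well-defined value on each element of $\mathcal Z$, obtained by choosing connections with the given supports. These values separate the elements of $\mathcal Z$. To see this, take a point on one of finitely many supports. It is isolated in the union of these supports with $x_1$ and $x_2$. By shadowing, the function which Lemma~\ref{fried} gives at this point is reduced and computes the multiplicity of that support.

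By Lemma~\ref{limit}, each indecomposable element of $\mathcal Z$ has the same values as some element of $\mathcal Z'$. The same is true in the other direction. So we obtain an isomorphism of monoids $\mathcal Z\cong\mathcal Z'$. The image of a pair is indecomposable and visits both $x_1'$ and $x_2'$, so it is a pair. We thus have a bijection of pairs,
\[B+C\ \longmapsto\ \beta(B,C)+\gamma(B,C).\]

The relation $(B+C)+(B_1+C_1)=(B+C_1)+(B_1+C)$ gives
\[\beta(B,C)+\beta(B_1,C_1)=\beta(B,C_1)+\beta(B_1,C).\]
Suppose $\beta(B,C)\neq\beta(B,C_1)$ for some $B,C,C_1$. Then $\beta(B_1,C)=\beta(B,C)$ and $\beta(B_1,C_1)=\beta(B,C_1)$ for all $B_1$. Any other value $\beta(B,C_2)$ differs from one of these two, so the same argument applies to $C_2$. Hence $\beta$ depends on only one of its variables, and so does $\gamma$. By bijectivity they depend on different variables. Replacing $\psi'$ by its inverse exchanges their roles and changes the signs of $\epsilon$ and $r$. So we may assume that $\beta=\beta(B)$ and $\gamma=\gamma(C)$.

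The limit in Lemma~\ref{limit} is now the same for every subsequence. Hence, for all large $n_1,n_2$, the orbit $\Phi z(b,c;n_1,n_2)$ shadows a path through one connection on $\beta(B)$ and one on $\gamma(C)$. The functions $h_i$ show that the exponents differ from $n_1,n_2$ by constants. We can absorb these constants into the connections. The result is a pair $b',c'$ which satisfies the last two equations of the lemma. Given $c'$, there is exactly one $b'$ on $\beta(B)$ with $[bc]=[b'c']$, and likewise with the roles exchanged.

Fix $b_0,c_0$ and such a pair $b_0',c_0'$. Define $b'$ and $c'$ in general by $[bc_0]=[b'c_0']$ and $[b_0c]=[b_0'c']$. These maps are equivariant bijections. Since $bc=bc_0+b_0c-b_0c_0$ as cycles, we have $[bc]=[b'c']$ for all $b,c$. Finally $|b'|-|b|=|c_0|-|c_0'|$ is constant, and moving $p_2'$ along $x_2'$ makes it zero.
\epf

\begin{lemma}\label{order}
The maps $u(b)\mapsto u(b')$ and $s(b)\mapsto s(b')$ are monotone along the leaves $W^u(p_1)$ and $W^s(p_2)$.
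\end{lemma}

\pf Both maps are well defined and injective by equivariance. Identify $W^u(p_1)$ and $W^s(p_1)$ with ${\mathbf R}$ by flat coordinates centered at $p_1$. The return map there is $(s,u)\mapsto(\Lambda^{-1}s,\Lambda u)$. Fix $c_1,c_2$ with $s(c_1)\neq s(c_2)$, and let $u(b_1)\neq u(b_2)$. Fix a large even integer $j$. The four points
\[e_{ik}=\big(\Lambda^{-j}s(c_i),\ \Lambda^{-j}u(b_k)\big)\]
are the corners of a small rectangle $R$ whose sides lie in $W^u(x_2)$ and $W^s(x_2)$.

The orbit of $e_{ik}$ is homoclinic to $x_2$. It follows $c_i$, goes $2j$ times around $x_1$, and then follows $b_k$. The closed orbit $z_{ik}=z(b_k,c_i;2j,n_2)$ shadows it as $n_2\to\infty$. Fix an orbit $y\neq x_1,x_2$ which meets $R$. For large $n_2$, the orbit $z_{ik}$ is homologous in $M-y$ to the sum of three terms:
\begin{itemize}
\item a path from $p_2$ to $e_{ik}$ in the suspended unstable leaf of $x_2$,
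\item a path from $e_{ik}$ to $p_2$ in the suspended stable leaf of $x_2$,
\item the cycle $n_2x_2$.
\end{itemize}
Changing $k$ changes the first path by an unstable side of $R$. Changing $i$ changes the second path by a stable side. So the alternating sum of the $z_{ik}$ is homologous to $\pm\partial R$, and
\begin{multline*}
\sum(-1)^{i+k}\lk(z_{ik},y)\\
=\eta\,\sgn\big(s(c_2)-s(c_1)\big)\,\sgn\big(u(b_2)-u(b_1)\big)\,\#(y\cap R),
\end{multline*}
where the sign $\eta$ depends only on the coordinates.

By Lemma~\ref{connections} the same formula holds for the orbits $\Phi z_{ik}$ and $\Phi y$, with primes on the right. The alternating sum of the periods of the $z_{ik}$ is zero. So by (\ref{link}) the two left sides differ by the factor $\epsilon$. Since $\#(y\cap R)>0$, the ratio of the signs of $u(b_2)-u(b_1)$ and $u(b_2')-u(b_1')$ does not depend on $b_1,b_2$. This proves the first assertion. The same argument near $p_2$ proves the second.
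\epf

{\em Proof of Theorem~\ref{rigid}} : {\em Construction of $G$} - Let $H=W^u(x_1)\cap W^s(x_2)$, and define $H'$ in the same way. Put
\[g\big(\psi^ju(b)\big)=\psi'^{\,j}u(b').\]
By equivariance this is a well-defined bijection $H\to H'$ with $g\psi=\psi'g$. Since $|b|=|b'|$, it takes $s(b)$ to $s(b')$. By Lemma~\ref{order}, it maps the points of $H$ on each leaf of $W^u(x_1)$ or $W^s(x_2)$ monotonically onto the points of $H'$ on the corresponding leaf.

We claim that $g$ is uniformly continuous for distance along the leaves. Given $\rho>0$, choose a compact arc $I'\subset W^s(p_2')$, with ends in $H'$, which meets every unstable arc of length $\rho$ at least twice. This is possible because the leaf is dense. Let $I\subset W^s(p_2)$ be the corresponding compact arc. There is $\delta>0$ such that no unstable arc of length less than $\delta$ meets $I$ twice. By monotonicity, two points of $H$ at unstable distance less than $\delta$ have images at unstable distance at most $\rho$. Stable distances are treated in the same way.

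Two points of $H$ in a small flat rectangle are joined by a short unstable segment and a short stable segment, which meet at a point of $H$. A small punctured neighborhood of a $k$-pronged point is covered by $2k$ such rectangles, each overlapping the next. So two nearby points of $H$ are always joined by a bounded number of short segments with corners in $H$. Hence $g$ is uniformly continuous for the metric of $\Sigma$, and so is $g^{-1}$. As $H$ and $H'$ are dense, $g$ extends to a homeomorphism $G:\Sigma\to\Sigma'$ with $G\psi=\psi'G$. It takes $x_i$ to $x_i'$ and polygons to polygons.

{\em The marked point and the orbits} - We have $b_{g(q)}=(b_q)'$. So by (\ref{poly}) and Lemma~\ref{connections}, every polygon $\gamma$ satisfies $[\gamma]=[G\gamma]$. Since $|\gamma|=0$, equation (\ref{link}) gives
\begin{equation}\label{pl}
\lk(G\gamma,\Phi y)=\epsilon\,\lk(\gamma,y)\qquad(y\neq x_1,x_2).
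\end{equation}
If $\gamma$ is the oriented boundary of a disc $\Delta\subset\Sigma$, then
\[\lk(\gamma,y)=\begin{cases}\#(y\cap\Delta)&\text{if }P\notin\Delta,\\ \#(y\cap\Delta)-|y|&\text{if }P\in\Delta.\end{cases}\]

Suppose that $G^{-1}(P')\neq P$. Choose $y\neq x_1,x_2$ which misses $G^{-1}(P')$, and let $\gamma$ be a very small polygon around that point. Then (\ref{pl}) reads $\pm|y|=0$, a contradiction. So $G(P)=P'$.

Now let $\gamma$ be a very small polygon around a point of $y$. Then (\ref{pl}) shows that $\Phi y$ passes through the image of that point, so $\Phi y=G(y)$. It also shows that $G$ preserves orientation exactly when $\epsilon=1$. If $\psi'$ was inverted in Lemma~\ref{connections}, then $\epsilon$ changed sign there. This gives the stated rule.
\epf

\section{Symplectic $4$-Manifolds Homeomorphic to $E(n)$}

Theorems~\ref{match} and \ref{rigid} already show that $E(n)_K$ determines the exterior of $K$. Linking numbers cannot see the orientation of $K$, since they are unchanged when all orbits are reversed. To obtain the exact classification we use the second nilpotent quotient of the group of a link of tori.

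\medskip
{\em Proof of Theorem~\ref{main}} : The ``if'' part is Lemma~\ref{mirror}. For the converse, take $\Phi$ and $\epsilon$ from Theorem~\ref{match}, and $G$ from Theorem~\ref{rigid}. By Lemma~\ref{mirror} we may replace $K'$ by its mirror image, which changes the signs of $\epsilon$ and $\tau$. So we may assume that $\tau=1$. Then $G$ suspends to a homeomorphism $\hat G:S^3-K\to S^3-K'$ which preserves the flows.

If $\epsilon=1$, then $\hat G$ preserves the orientations of the complement and of the fibers. By the theorem of Gordon and Luecke \cite{gl}, $K$ and $K'$ are then isotopic as oriented knots. We assume that $\epsilon=-1$ and derive a contradiction.

{\em An automorphism which inverts orbits} - Fix $L\subset\OO(K)$ with seven elements. Since $E(n)-\nu F$ is simply connected,
\[\pi:=\pi_1\Big(E(n)_K-\bigcup_{x\in L}T_x\Big)=\pi_1(S^3-L)/\langle\!\langle K\rangle\!\rangle ,\]
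and $\theta$ is trivial in $\pi$. Given two more orbits $y_1,y_2$, take the diffeomorphism of Theorem~\ref{match} for $L\cup\{y_1,y_2\}$. It takes each meridian $\mu_x$ to $\mu_{\Phi x}$. It preserves the orientation of $T_{y_i}$ and reverses $\theta$, so it takes $y_i$ to a conjugate of $(\Phi y_i)^{-1}$. On the other hand, $\hat G$ reverses the meridians and takes $y_i$ to $\Phi y_i$. Comparing the two, we get an automorphism $\iota$ of $\pi$ which acts by $-1$ on $V=H_1(\pi;\Q)$ and takes each $y_i$ to a conjugate of $y_i^{-1}$.

The rational two-step nilpotent quotient of $\pi$ has Lie algebra $V\oplus(\Lambda^2V/\mathcal R)$, where $\mathcal R$ is the image of $H_2(\pi;\Q)$. The space obtained from $S^3-L$ by attaching a disc along $K$ has $b_1=b_2=6$. So $\dim V=6$ and $\dim\mathcal R\leq6$.

Suppose that $y_1,y_2$, or multiple covers of them, represent words $\alpha\beta\gamma$ and $\alpha\gamma\beta$. Let $v\in V$ be their common homology class. The logarithms of these words differ by $\beta\wedge\gamma$, and conjugation changes each logarithm only by an element of $v\wedge V$. The map $\iota$ fixes $\beta\wedge\gamma$, but it negates both logarithms modulo $v\wedge V$. Therefore
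\begin{equation}\label{nil}
\beta\wedge\gamma\ \in\ \mathcal R+(\alpha+\beta+\gamma)\wedge V .
\end{equation}
The right side has dimension at most $11$, whereas $\dim\Lambda^2V=15$ and decomposable elements span $\Lambda^2V$. So (\ref{nil}) fails on a non-empty Zariski open set of triples in $V^3$.

{\em Choice of the orbits} - Take a regular orbit $x_0\notin L$, and consider the connections from $x_0$ to itself. By (\ref{poly}), applied to small polygons around points of $L$, their classes span $V$. Hence $V$ is spanned by finitely many loops $bx_0^j$, where the exponents $j$ can be taken as large as we like. By shadowing, every non-empty positive word in these loops is freely homotopic in $M-L$ to a multiple of an orbit outside $L$. The classes of such words are Zariski dense in $V$. So we can choose positive words $\alpha,\beta,\gamma$ which violate (\ref{nil}), and take for $y_1,y_2$ the orbits of $\alpha\beta\gamma$ and $\alpha\gamma\beta$. This is the required contradiction.
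\epf

For each $g\geq2$, F. Misev \cite{m} constructed infinitely many hyperbolic fibered knots which have the Alexander polynomial of the torus knot $T(2,2g+1)$ and are pairwise distinct up to mirror image. Combining his knots with the knot surgery formula of \cite{fs1}, we see how much Theorem~\ref{main} adds to the Seiberg-Witten invariant.

\begin{corollary}
For each $n\geq1$ and $g\geq2$, Misev's knots of genus $g$ give pairwise deformation inequivalent symplectic manifolds which are homeomorphic to $E(n)$ and have the same Seiberg-Witten invariants. For $n=1$ they have $b_2^+=1$ and are homeomorphic to ${\mathbf{CP}}^2\sharp9\overline{\mathbf{CP}}^2$.
\end{corollary}

{\em Remark 1.} Suppose that the smooth conjecture of Fintushel and Stern fails for two hyperbolic fibered knots which are distinct up to mirror image. By Theorem~\ref{main}, one smooth homotopy $K3$ surface then carries two deformation inequivalent symplectic forms whose canonical classes agree up to sign.

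\medskip
{\em Remark 2.} If $b_2^+=1$ and $c_1^2>0$, the orthogonal complement of $c_1$ is negative definite, so there is no class $f$ as in Section 3. Our method therefore says nothing about the manifolds of \cite{p}, and we do not know whether they are deformation equivalent to one another.

\end{document}
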